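\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\clB}{\mathcal B}
\newcommand{\clC}{\mathcal C}
\newcommand{\clD}{\mathcal D}
\newcommand{\clE}{\mathcal E}
\newcommand{\clG}{\mathcal G}
\newcommand{\clK}{\mathcal K}
\newcommand{\clN}{\mathcal N}
\newcommand{\clR}{\mathcal R}
\newcommand{\clS}{\mathcal S}
\newcommand{\clT}{\mathcal T}
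\newcommand{\clW}{\mathcal W}
\newcommand{\clY}{\mathcal Y}
\newcommand{\Cc}{\mathcal C^\infty_{\mathrm c}}
\newcommand{\bfn}{\mathbf n}
\newcommand{\bft}{\mathbf t}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\rmi}{\mathrm i}
\newcommand{\ya}{y_{\mathtt a}}
\newcommand{\reach}{\rightsquigarrow}

\begin{document}
\title[Controllability by a single localized actuator]{Approximate controllability for 2D Euler equations by a single localized actuator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that one scalar input suffices for the $L^2$-approximate controllability of the Euler equations, in any time and in any smooth bounded planar domain. The actuator is an explicit sum of three radial vortices, and it can be placed inside any given open set. In $W^{1,p}$, $1<p<\infty$, Kelvin's circulation law is the only obstruction. With one more actuator for each boundary component, approximate controllability holds in every $\clC^k$ norm. On the torus, the single actuator controls both the Euler and the Navier--Stokes equations, up to the mean velocity. This answers the two-dimensional case of a question of Agrachev.
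\end{abstract}
\maketitle

\section{Introduction}
Let $y(t,x)\in\R^2$ be the velocity of an incompressible fluid filling a two-dimensional domain~$\Omega$, for $t\in[0,T]$. We act on the fluid through $M$ fixed vector fields, the actuators $U=\{\Phi_1,\dots,\Phi_M\}$:
\begin{equation}\label{sys}
\tfrac{\p y}{\p t}-\nu\Delta y+(y\cdot\nabla)y+\nabla p=f+U^\diamond u,\qquad \diver y=0,\qquad \bfn\cdot y|_{\p\Omega}=0,\qquad y(0)=y_0.
\end{equation}
Here $U^\diamond u\coloneqq\sum_{k=1}^Mu_k\Phi_k$, the input $u(t)\in\R^M$ is to be chosen, the force $f$ is given, and $\bfn$ is the outward unit normal. Two situations are treated in parallel.

\begin{assumption}\label{A:domain}
Either $\nu=0$ and $\Omega\subset\R^2$ is a bounded connected open set with $\clC^\infty$ boundary, whose components are $\Gamma_1,\dots,\Gamma_\varkappa$ (the \emph{bounded case}); or $\nu\ge0$ and $\Omega=\T^2=(\R/2\ell\Z)^2$, $\ell>0$ (the \emph{periodic case}, in which the boundary condition is dropped).
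\end{assumption}

\subsection{Approximate controllability and saturating sets}
We look for a set $U$, independent of $T$, $f$, and $y_0$, for which the reachable states $y(T)$ are dense. The standard tool is the method of Agrachev and Sarychev~\cite{AS05,AS06}. One applies the bilinear term of the equation repeatedly to the actuators, and calls them saturating if the fields so produced span a dense subspace.

For the Euler equations in the bounded case, Rodrigues~\cite[Thm.~2.4]{Rod24} proved that a saturating set yields approximate controllability in~$L^2$. He found such a set for the unit disk~\cite[Thm.~2.5]{Rod24}; it has more than ten elements, each supported on the whole disk. Stronger norms, localized actuators, and other domains are left open in~\cite[Sects.~6.2--6.4]{Rod24}. The localization problem had been posed by Agrachev~\cite[Sect.~VII]{Agr14} for the torus.

\begin{question}\label{Q:main}
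Given $\Omega$ and a nonempty open set $\omega\subset\Omega$, is~\eqref{sys} approximately controllable by finitely many actuators supported in~$\omega$? If so, by how many, and in which norms?
\end{question}

Saturating sets alone cannot answer this question. The bilinear term does not enlarge the support of the vorticity, so all fields produced from actuators supported in $\omega$ are irrotational outside~$\overline\omega$.

\subsection{Novelties}
We show that \emph{one} actuator is enough, for every $\Omega$ and every~$\omega$. In the bounded case, Theorem~\ref{T:one} gives the conclusion of~\cite[Thm.~2.4]{Rod24} with $M=1$ and with no saturation hypothesis. It also gives exact controllability of finite-dimensional projections, and identifies the smooth targets which can be approached in~$W^{1,p}$. Theorem~\ref{T:smooth} gives approximate controllability in all $\clC^k$ norms with $\varkappa+1$ localized actuators; at least $\varkappa$ are necessary.

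The proof enlarges the usual saturation procedure by the solution operators of the Euler equations linearized along suitable trajectories. Our actuator lies on a time-periodic Euler flow, along which the linearized equations have explicit solutions. These allow us to move a small vortex freely in some disk. Two such vortices that barely overlap produce a stress concentrated near a point, and so we obtain all stresses supported in a smaller disk. The potential flows induced by these stresses then carry this disk to every point of~$\Omega$.

\subsection{Euler versus Navier--Stokes equations}
We follow each auxiliary trajectory at high speed, first forwards and then backwards. Viscosity has an effect of order one on each leg, but the two effects cancel. Hence the proof covers the Navier--Stokes equations on the torus (Theorem~\ref{T:torus}), which is the two-dimensional case of Agrachev's problem. Viscous fluids in bounded domains are not treated.

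\subsection{Related literature}
Finitely many actuators without localization are used in~\cite{AS05,AS06} on the torus, in~\cite{AS08} on the sphere and on generic domains under Lions boundary conditions, and in~\cite{Shi06,Shi07,Ner10} in three dimensions. Saturating families on general compact manifolds, for equations with power nonlinearities, are constructed in~\cite{BDP26}.

Localized controls with values in an infinite-dimensional space are handled by Coron's return method~\cite{Cor96,CF96}. When a boundary control misses some components of~$\p\Omega$, approximate controllability of the Euler equations in $L^p$ is due to Coron~\cite{Cor96}, and in $W^{1,p}$, under Kelvin's condition, to Glass~\cite{Gla01}. Theorem~\ref{T:one} is a scalar-input counterpart of these results.

The works closest to Question~\ref{Q:main} that we know of concern the torus. Nersesyan and Rissel~\cite{NR25} control the Navier--Stokes equations by four scalar inputs; their spatial profiles depend on time, and $\omega$ must contain two cuts making the torus simply connected. Rissel~\cite{Ris25} uses finitely many time-independent actuators in an arbitrary~$\omega$ for the Boussinesq system, where the velocity is driven through a controlled temperature.

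Several of our tools are borrowed. The study of translations which can be realized in arbitrarily small time goes back to Jurdjevic and Kupka~\cite{JK85}; see~\cite{GHM18} for partial differential equations. Linearization along a large and fast trajectory is the return method, which was combined with finite-dimensional forcing in~\cite{Ner21}. The topological argument for projections comes from~\cite{AS06,Shi07}. Euler flows made of radial vortices carried by a locally rigid motion are also known; see Crouseilles and Faou~\cite{CrF13} and the discussion in~\cite{EFR25}.

\subsection{Contents and notation}
The results are stated in Section~\ref{S:main}. Section~\ref{S:crit} proves a controllability criterion, which is verified for our actuators in Sections~\ref{S:sat} and~\ref{S:bdry}. The main theorems are deduced in Section~\ref{S:concl}, and Section~\ref{S:final} contains final remarks. Auxiliary lemmas are proven in the Appendix.

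We write $(\cdot,\cdot)$ for the scalar product of $L^2$, $|\cdot|_k$ for the norm of $W^{k,2}(\Omega)$, and $D(p,r)$ for the open disk with center $p$ and radius~$r$. Further, $v^\perp\coloneqq(-v_2,v_1)$, $\nabla^\perp\psi\coloneqq(\nabla\psi)^\perp$, $\curl v\coloneqq\p_1v_2-\p_2v_1$, and $\bft\coloneqq\bfn^\perp$. Points of the plane are sometimes written as complex numbers.

\section{Definitions and main results}\label{S:main}
Let $H$ be the space of divergence-free fields in $L^2(\Omega)^2$ which are tangent to $\p\Omega$, and let $\Pi$ be the orthogonal projection onto~$H$. The space $X\coloneqq H\cap\clC^\infty(\overline\Omega)^2$ carries the $\clC^\infty$ topology. With $B(a,z)\coloneqq\Pi((a\cdot\nabla)z)$, system~\eqref{sys} reads
\begin{equation}\label{evol}
\dot y-\nu\Delta y+B(y,y)=f+U^\diamond u,\qquad y(0)=y_0.
\end{equation}
We shall use two expressions for the linearized operator,
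\begin{equation}\label{clB}
\clB(a)z\coloneqq B(a,z)+B(z,a)=\Pi\diver(a\otimes z+z\otimes a)=\Pi\bigl((\curl z)a^\perp+(\curl a)z^\perp\bigr).
\end{equation}
In the bounded case, let $\gamma(y)\coloneqq\bigl(\int_{\Gamma_k}y\cdot\bft\bigr)_{1\le k\le\varkappa}\in\R^\varkappa$ be the vector of circulations, and
\[
X_0\coloneqq\{y\in X\mid\gamma(y)=0\},\qquad Z\coloneqq\{y\in X_0\mid\curl y\text{ vanishes to infinite order on }\p\Omega\}.
\]

\begin{definition}[The actuator]\label{D:Phi}
Fix a smooth function $\chi$ on $[0,\infty)$ with $\chi=1$ on $[0,\frac12]$, $\chi>0$ on $[0,1)$, and $\chi=0$ on $[1,\infty)$. The \emph{vortex} with center $p$ and radius $r$ is the divergence-free field
\[
V_{p,r}(x)\coloneqq\chi(|x-p|/r)\,(x-p)^\perp,
\]
and its \emph{core} is $D(p,r/2)$. Given a nonempty open set $\omega\subset\Omega$, choose the origin and the unit of length so that $\overline{D(0,3)}$ is a disk embedded in~$\omega$. We set
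\begin{equation}\label{Phi}
\Phi\coloneqq V_{0,3}+V_{1,\frac1{10}}+V_{\rme^{\rmi/4},\frac1{200}}\in X\cap\Cc(\omega)^2.
\end{equation}
\end{definition}

In the following three theorems $T>0$ and $\omega$ are arbitrary, and inputs belong to $\Cc((0,T),\R^M)$. We denote by $P_F$ the orthogonal projection of $H$ onto a subspace~$F$.

\begin{theorem}\label{T:one}
In the bounded case, let $U=\{\Phi\}$.
\begin{enumerate}[label={\rm(\roman*)}]
\item Let $0<\alpha<1$, $y_0\in H\cap\clC^{1,\alpha}(\overline\Omega)^2$, and $f\in\clC([0,T],H\cap\clC^{1,\alpha}(\overline\Omega)^2)$. For every $\ya\in H$, $\varepsilon>0$, and finite-dimensional subspace $F\subset H$, there is an input such that
\[
|y(T)-\ya|_{0}<\varepsilon\qquad\text{and}\qquad P_Fy(T)=P_F\ya.
\]
\item Let $y_0\in X$, $f\in\clC([0,T],X)$, and $1<p<\infty$. A field $\ya\in X$ is a $W^{1,p}$-limit of reachable states $y(T)$ if, and only if, $\gamma(\ya)=\gamma(y_0)+\int_0^T\gamma(f)\,\rmd t$.
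\item If $y_0=0$ and $f=0$, the closure in $X$ of the set of reachable states $y(T)$ is~$Z$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:smooth}
In the bounded case, let $\omega_k\subset\overline\Omega$ be a relatively open set meeting $\Gamma_k$, $1\le k\le\varkappa$. There are $\Psi_k\in X$, supported in $\omega_k$, such that for $U=\{\Phi,\Psi_1,\dots,\Psi_\varkappa\}$, every $y_0\in X$, and every $f\in\clC([0,T],X)$, the reachable states $y(T)$ are dense in~$X$. With fewer than $\varkappa$ actuators they are never dense in $X$, not even for the $\clC^0$ norm.
\end{theorem}

\begin{theorem}\label{T:torus}
In the periodic case, let $\nu\ge0$, $U=\{\Phi\}$, and $f\in\clC([0,T],X)$. Let $y_0,\ya\in X$ satisfy $\int_\Omega\ya=\int_\Omega y_0+\int_0^T\!\int_\Omega f$. For every integer $k\ge0$, $\varepsilon>0$, and finite-dimensional space $F\subset H$ of fields with zero mean, there is an input such that $|y(T)-\ya|_k<\varepsilon$ and $P_Fy(T)=P_F\ya$. If $\nu>0$, any $y_0\in H$ is allowed.
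\end{theorem}

The condition on the means is necessary, since every divergence-free field supported in a disk has zero mean.

The proofs rest on the following substitute for saturating sets. For $a\in\clC^1([0,\tau],X)$ and $s,t\in[0,\tau]$, let $S_a(t,s)\colon X\to X$ be the operator $z(s)\mapsto z(t)$ associated with the equation $\dot z+\clB(a)z=0$; see Lemma~\ref{L:limit}.

\begin{definition}\label{D:stable}
A closed linear subspace $E\subseteq X$ is \emph{stable} if it has the following two properties.
\begin{enumerate}[label={\rm(S\arabic*)}]
\item\label{S1} If $a\in\clC^1([0,\tau],X)$ solves $\dot a+B(a,a)=b$, with $b$ independent of time and $a(0),a(\tau),b\in E$, then $S_a(0,s)E\subseteq E$ for all $s\in[0,\tau]$.
\item\label{S2} If $a_1,\dots,a_n\in E$ and $\sum_iB(a_i,a_i)\in E$, then $B(a_i,a_i)\in E$ for each~$i$.
\end{enumerate}
For $U\subset X$, we denote by $\clE(U)$ the intersection of all stable subspaces containing~$U$. It is stable.
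\end{definition}

To treat smooth and nonsmooth data together, we let the state space $\clY$ be one of the following:
\begin{enumerate}[label={\rm(\alph*)}]
\item\label{Ya} $\clY=X$, with $f\in\clC([0,T],X)$;
\item\label{Yb} in the bounded case, $\clY=H\cap\clC^{1,\alpha}(\overline\Omega)^2$ \emph{endowed with the $L^2$ norm}, with $f$ as in Theorem~\ref{T:one}(i).
\end{enumerate}

\begin{theorem}\label{T:crit}
Let $U\subset X$ be finite, let $y_0,\ya\in\clY$, and let $y^0$ solve~\eqref{evol} with $u=0$. Suppose that $\ya-y^0(T)$ lies in the closure of $\clE(U)$ in~$\clY$. Let $\clN$ be a neighborhood of zero in $\clY$, and let $L\colon\clY\to\R^N$, $N\ge0$, be linear and continuous with $L\clE(U)=\R^N$. Then there is $u\in\Cc((0,T),\R^M)$ such that $y(T)-\ya\in\clN\cap\ker L$.
\end{theorem}

\begin{theorem}\label{T:sat}
In the bounded case, $Z\subseteq\clE(\{\Phi\})$. In the periodic case, $\clE(\{\Phi\})$ contains every field in $X$ with zero mean.
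\end{theorem}

\begin{theorem}\label{T:bdry}
In the bounded case, with $\omega_k$ as in Theorem~\ref{T:smooth}, there are $\Psi_k\in X$ supported in $\omega_k$ such that $\clE(\{\Phi,\Psi_1,\dots,\Psi_\varkappa\})=X$.
\end{theorem}

\section{Proof of Theorem~\ref{T:crit}}\label{S:crit}
We show that the directions in which the state can be translated in arbitrarily small time form a stable subspace. We extend $f$ by $f(t)\coloneqq f(T)$ for $t>T$.

\subsection{Auxiliary results}
We use the classical global well-posedness of~\eqref{evol} in two dimensions; see~\cite{Kat67,Tem75,Tem01} and~\cite[Sect.~3.1.2]{Rod24}. For continuous inputs there is a unique solution, which takes values in~$\clY$. In case~\ref{Ya} it belongs to $\clC^1([0,\infty),X)$. In case~\ref{Yb} it belongs to $\clC([0,\infty),\clC^1(\overline\Omega)^2)\cap\clC^1([0,\infty),H)$; H\"older regularity persists because the vorticity is transported by a Lipschitz flow.

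Rescalings of~\eqref{evol} will lead to equations of the form
\begin{equation}\label{pert}
\dot r+\clB(a)r+\epsilon\bigl(B(r,r)-\nu\Delta r\bigr)=h\quad\text{on }[0,\tau],\qquad 0\le\epsilon\le1.
\end{equation}
Here $a$, $h$, and $r$ take values in $\clY$, the functions $a$ and $h$ are piecewise continuous, and $r$ is a continuous, piecewise classical solution. The next two lemmas are proven in Appendices~\ref{Apx:est} and~\ref{Apx:limit}.

\begin{lemma}\label{L:est}
Let $k=0$, or let $k\ge3$ and $\clY=X$. Given $\tau,R>0$, there are $C,\delta>0$ such that, if $r$ solves~\eqref{pert} and $\sup_t|a|_{\clC^{k+1}}\le R$, then
\[
\sup_t|r|_k\le C\mu\quad\text{whenever}\quad\epsilon\mu\le\delta,\qquad\text{where }\mu\coloneqq|r(0)|_k+\textstyle\int_0^\tau|h|_k\,\rmd t.
\]
\end{lemma}

Apply this with $\epsilon=1$ to the difference of two solutions of~\eqref{evol}, with one of them in the role of~$a$. We see that the final state depends continuously, in $\clY$, on the initial time, the duration, the initial state, and the input (in the uniform norm).

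Let $\widehat\clY\coloneqq X$ in case~\ref{Ya} and $\widehat\clY\coloneqq H$ in case~\ref{Yb}.

\begin{lemma}\label{L:limit}
Let $a\in\clC^1([0,\tau],X)$ and $h\in\clC([0,\tau],X)$. The equation $\dot z+\clB(a)z=h$ is uniquely solvable in $X$, forwards and backwards in time. The operators $S_a(t,s)$ are continuous on $X$ and extend continuously to~$H$. Moreover, let $z_n$ solve~\eqref{pert} with data $(\epsilon_n,a_n,h_n)$, where $\epsilon_n\to0$, $a_n\to a$ in $\clC([0,\tau],X)$, $h_n\to h$ in $\clC([0,\tau],\widehat\clY)$, and $z_n(0)\to z_0$ in~$\widehat\clY$. Then
\[
z_n(t)\to S_a(t,0)z_0+\textstyle\int_0^tS_a(t,s)h(s)\,\rmd s\quad\text{in }\widehat\clY,\qquad t\in[0,\tau].
\]
\end{lemma}

\subsection{Translations in small time}
Fix a compact metric space $Q$ of parameters. A \emph{family of states} is an element of $\clC(Q,\clY)$, a space which we endow with uniform convergence. A \emph{family of inputs} of duration $\tau\ge0$ is a finite sum $\sum_jc_j(q)u_j$, with $c_j\in\clC(Q,\R)$ and $u_j\in\Cc((0,\tau),\R^M)$. When started at time $t$ from a family of states $y$, it produces a family of states $\widetilde y$ at time $t+\tau$. We write
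\[
(t,y)\reach(t',y')
\]
if $(t',y')$ is in the closure, in $[0,\infty)\times\clC(Q,\clY)$, of the set of all pairs $(t+\tau,\widetilde y)$ so obtained.

By definition, this relation is preserved under limits in $(t',y')$. It is also transitive. Indeed, a family of inputs which steers $(t',y')$ into a given open set does the same for all pairs near $(t',y')$, by continuous dependence and compactness of~$Q$; and families of inputs can be concatenated. Consequently,
\[
E\coloneqq\bigl\{e\in X\bigm|(t,y)\reach(t,y+ce)\text{ for all }t\ge0,\ y\in\clC(Q,\clY),\ c\in\clC(Q,\R)\bigr\}
\]
is a closed linear subspace of~$X$. We shall prove that $E$ contains $U$ and is stable. All limits below are uniform on $Q$, because Lemmas~\ref{L:est} and~\ref{L:limit} can be applied along any convergent sequence of parameters.

Let $\kappa\in\Cc(0,1)$ have integral one, and apply the force $\epsilon^{-1}c\,\kappa((\cdot-t)/\epsilon)\Phi_i$. The state $z(\sigma)$ at time $t+\epsilon\sigma$ solves~\eqref{pert} on $[0,1]$ with $a=0$ and $h=c\kappa\Phi_i+\epsilon f(t+\epsilon\,\cdot)$. By Lemma~\ref{L:limit}, $z(1)\to y+c\Phi_i$ as $\epsilon\to0$. Thus $U\subset E$.

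\subsection{Property~\ref{S2}}
Let $a\in E$ and $c\ge0$. Starting from $(t,y)$, add $\lambda\sqrt c\,a$, let the system evolve without control during a time $\lambda^{-2}$, and subtract $\lambda\sqrt c\,a$. Write the state at time $t+\lambda^{-2}\sigma$ as $\lambda\sqrt c\,a+z(\sigma)$. Then
\[
\dot z+\clB(\lambda^{-1}\sqrt c\,a)z+\lambda^{-2}\bigl(B(z,z)-\nu\Delta z\bigr)=-cB(a,a)+\lambda^{-1}\nu\sqrt c\,\Delta a+\lambda^{-2}f.
\]
Letting $\lambda\to\infty$, Lemma~\ref{L:limit} gives $(t,y)\reach(t,y-cB(a,a))$.

Now let $a_1,\dots,a_n\in E$ and $b\coloneqq\sum_iB(a_i,a_i)\in E$. For $c\ge0$ we can translate by $-cB(a_1,a_1)$, and also by $cB(a_1,a_1)=cb-\sum_{i\ge2}cB(a_i,a_i)$. Splitting a general $c$ into its positive and negative parts, we find $B(a_1,a_1)\in E$. The same holds for the other indices.

\subsection{Constant forces with values in $E$}\label{sS:force}
Let $b\in E$, and let $y^b(\sigma)$ be the state at time $t+\sigma$ of the solution issued from $(t,y)$ with right-hand side $f+b$. We claim that $(t,y)\reach(t+\tau,y^b(\tau))$ for all $\tau>0$.

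Let $y_n(\sigma)$ evolve from $(t,y)$ without control, except that $\frac\tau nb$ is added at $\sigma=\frac{j\tau}n$, $1\le j\le n$. By transitivity, $(t,y)\reach(t+\tau,y_n(\tau))$. Put $d_n(\sigma)\coloneqq(\frac\tau n\lfloor\frac{n\sigma}\tau\rfloor-\sigma)b$, which tends to zero in $X$ uniformly in~$\sigma$. The function $r\coloneqq y_n-y^b-d_n$ is continuous and solves
\[
\dot r+\clB(y^b+d_n)r+B(r,r)-\nu\Delta r=\nu\Delta d_n-\clB(y^b)d_n-B(d_n,d_n).
\]
By Lemma~\ref{L:est}, $y_n(\tau)\to y^b(\tau)$. This remains true if $y_n$ starts from $y(q_n)$ and $y^b$ from $y(q)$, with $q_n\to q$. The claim follows.

\subsection{Property~\ref{S1}}
Let $a$, $b$, $\tau$, $s$ be as in~\ref{S1}, and let $e\in E$, $c\in\clC(Q,\R)$, and $\lambda\ge1$. Starting from $(t,y)$, we perform the following operations.
\begin{enumerate}
\item Add $\lambda a(0)$.
\item Apply the force $\lambda^2b$ during a time $\tau/\lambda$, and add $ce$ when the time $s/\lambda$ has elapsed.
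\item Add $-2\lambda a(\tau)$.
\item Apply the force $\lambda^2b$ during a time $\tau/\lambda$.
\item Add $\lambda a(0)$.
\end{enumerate}
Call the result $y_\lambda$. By Section~\ref{sS:force} and transitivity, $(t,y)\reach(t+2\tau/\lambda,y_\lambda)$.

During~(2), write the state at time $t+\sigma/\lambda$ as $\lambda a(\sigma)+z_\lambda(\sigma)$. Then $z_\lambda(0)=y$ and, apart from the jump at $\sigma=s$,
\begin{equation}\label{leg}
\dot z_\lambda+\clB(a)z_\lambda+\lambda^{-1}\bigl(B(z_\lambda,z_\lambda)-\nu\Delta z_\lambda\bigr)=\nu\Delta a+\lambda^{-1}f.
\end{equation}
Lemma~\ref{L:limit}, applied on $[0,s]$ and on $[s,\tau]$, shows that $z_\lambda(\tau)\to z(\tau)$ as $\lambda\to\infty$, where
\begin{equation}\label{leglim}
\dot z+\clB(a)z=\nu\Delta a,\qquad z(0)=y+cS_a(0,s)e.
\end{equation}
In case~\ref{Yb}, the solution $z$ is defined through the extension of $S_a$ to~$H$.

The reversed curve $\check a(\sigma)\coloneqq-a(\tau-\sigma)$ solves the same equation as $a$, and after~(3) the state is $\lambda\check a(0)+z_\lambda(\tau)$. Hence, during~(4), the state is $\lambda\check a+\check z_\lambda$, where $\check z_\lambda$ solves~\eqref{leg} with $\check a$ in place of $a$, and $\check z_\lambda(0)=z_\lambda(\tau)$. Now, $\sigma\mapsto z(\tau-\sigma)$ solves the equation in~\eqref{leglim} with $\check a$ in place of~$a$. By Lemma~\ref{L:limit} again,
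\[
y_\lambda=\check z_\lambda(\tau)\to z(0)=y+cS_a(0,s)e.
\]
Thus $S_a(0,s)e\in E$. We have shown that $E$ is stable, and so $\clE(U)\subseteq E$ for every choice of~$Q$.

\subsection{Conclusion}
Take a neighborhood $\clN'$ of zero with $\clN'+\clN'+\clN'\subset\clN$, and a linear right inverse $\Lambda\colon\R^N\to\clE(U)$ of~$L$. Let $Q\coloneqq\{q\in\R^N\mid|q|\le\eta\}$, with $\eta>0$ so small that $\Lambda Q\subset\clN'$. Set $\clN''\coloneqq\{z\in\clN'\mid|Lz|<\eta/2\}$, and choose $e\in\clE(U)$ with $y^0(T)+e-\ya\in\clN''$.

For each $t<T$ we have $(0,y_0)\reach(t,y^0(t)+e+\Lambda q)$. Hence there are families of inputs, of durations $t_n<T$ with $t_n\to T$, whose final states converge to $y^0(T)+e+\Lambda q$. Extend them by zero up to time~$T$. By continuous dependence, for large $n$ the corresponding solutions $y_q$ satisfy
\[
y_q(T)-(y^0(T)+e+\Lambda q)\in\clN''\quad\text{for all }q\in Q.
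\]
Then $y_q(T)-\ya\in\clN$ for all $q$, and $q\mapsto q-L(y_q(T)-\ya)$ maps $Q$ continuously into itself. At a fixed point, given by Brouwer's theorem, we have $L(y_q(T)-\ya)=0$.\qed

\section{Proof of Theorem~\ref{T:sat}}\label{S:sat}
\subsection{Auxiliary results}\label{sS:aux}
\begin{lemma}\label{L:steady}
Let $E$ be stable, $a\in E$, and $B(a,a)\in E$. Then $\clB(a)E\subseteq E$. Moreover, if $z\in\clC^1([0,\tau],X)$, $z(0)\in E$, and $\dot z+\clB(a)z\in E$ at all times, then $z$ takes values in~$E$.
\end{lemma}
\begin{proof}
By~\ref{S1} for the constant curve $-a$, the operators $S_a(t,0)=S_{-a}(0,t)$, $t\ge0$, preserve~$E$. Since $E$ is closed, the two claims follow by differentiation at $t=0$ and by Duhamel's formula.
\end{proof}

\begin{lemma}\label{L:vortex}
A linear combination $a$ of vortices with disjoint supports satisfies $B(a,a)=0$. Further, let $p(t)=c+\rme^{\rmi t}(p(0)-c)$, and let $a\in X$ coincide with $(x-c)^\perp$ on the support of $z(t)\coloneqq V_{p(t),r}$ for all~$t$. Then $\dot z+\clB(a)z=0$.
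\end{lemma}
\begin{proof}
Write $V=V_{p,r}$ and $\chi=\chi(|x-p|/r)$. With $\xi\coloneqq(x-c)^\perp=(p-c)^\perp+(x-p)^\perp$ we find
\[
(V\cdot\nabla)V=-\chi^2\,(x-p),\qquad(\xi\cdot\nabla)V+(V\cdot\nabla)\xi=((p-c)^\perp\cdot\nabla)V-2\chi\,(x-p).
\]
The radial fields are gradients of compactly supported functions, so $\Pi$ annihilates them. Finally, $\dot z=-((p-c)^\perp\cdot\nabla)V\in X$.
\end{proof}

We shall also use three standard facts.
\begin{enumerate}[label={\rm(F\arabic*)}]
\item\label{F1} If $O\subset\R^2$ is open and connected, each function in $\Cc(O)$ with zero mean is the divergence of a field in $\Cc(O)^2$, and hence also the curl of such a field.
\item\label{F2} In the bounded case, $\curl$ is an isomorphism from $X_0$ onto the functions in $\clC^\infty(\overline\Omega)$ with zero mean, and $|y|_{W^{1,p}}\le C_p|\curl y|_{L^p}$ for $y\in X_0$ and $1<p<\infty$.
\item\label{F3} A smooth function whose derivatives of order at most $N$ vanish on $\p\Omega$ is a $\clC^N$-limit of functions in $\Cc(\Omega)$. If it has zero mean, these can be taken with zero mean.
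\end{enumerate}
In the rest of this section, $E\coloneqq\clE(\{\Phi\})$, $\rho\coloneqq\frac1{200}$, and $V_p\coloneqq V_{p,\rho}$.

\subsection{The periodic orbit through the actuator}
Put
\[
A\coloneqq V_{0,3},\qquad W^\theta\coloneqq V_{\rme^{\rmi\theta},\frac1{10}}+V_{\rme^{\rmi(\theta+1/4)}},\qquad\dot W^\theta\coloneqq\p_\theta W^\theta,
\]
so that $\Phi=A+W^0$. The two vortices in $W^\theta$ have disjoint supports, since their centers are at distance $2\sin\frac18>0.24$. They lie in the core of $A$ and in the sector $|\arg x-\theta|<0.3$. In particular, $W^\theta$ and $W^{\theta'}$ have disjoint supports if $\dist(\theta-\theta',2\pi\Z)\ge1$. By Lemma~\ref{L:vortex},
\begin{equation}\label{Wrel}
B(A,A)=0,\qquad B(W^\theta,W^\theta)=0,\qquad\dot W^\theta+\clB(A)W^\theta=0.
\end{equation}
Therefore $a(t)\coloneqq A+W^t$ solves $\dot a+B(a,a)=0$, with $a(0)=a(4\pi)=\Phi$.

Let $s\in[0,4\pi]$ with $\dist(s,2\pi\Z)\ge1$. We claim that
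\[
z(t)\coloneqq A+(t-s)\dot W^t+W^{t-s}
\]
solves $\dot z+\clB(a)z=0$. Indeed, $\dot W^t=\dot a$ solves this equation, so
\[
\dot z+\clB(a)z=\bigl(\clB(a)A+\dot W^t\bigr)+\bigl(\dot W^{t-s}+\clB(A)W^{t-s}\bigr)+\clB(W^t)W^{t-s}.
\]
Both brackets vanish by~\eqref{Wrel}, and the last term vanishes because the supports are disjoint.

Since $z(s)=\Phi$, property~\ref{S1} gives $z(0)=A-s\dot W^0+W^{-s}\in E$. For $\theta\in[1,2\pi-1]$, take $s=2\pi-\theta$ and $s=4\pi-\theta$. Subtracting, we get $\dot W^0\in E$, and then $A+W^\theta\in E$. Hence
\begin{equation}\label{Wdiff}
W^\theta-W^{\theta'}\in E\quad\text{for all }\theta,\theta'\in[1,2\pi-1].
\end{equation}

\subsection{Moving the small vortex}
Write $p\sim p'$ if $V_p-V_{p'}\in E$. This is an equivalence relation. We show that
\begin{equation}\label{Vdiff}
p\sim p'\quad\text{for all }p,p'\in D(-1,\tfrac1{25}).
\end{equation}
Let $c=\rme^{\rmi\theta}$ with $|\theta-\pi|\le\frac1{10}$, and let $0<r\le\frac1{25}$. Choose $\delta\in(0,\frac1{20})$ so that $p\coloneqq\rme^{\rmi(\theta-\delta)}$ satisfies $|p-c|=r$. By~\eqref{Wdiff}, the fields
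\[
a\coloneqq W^\theta-W^{\pi/2},\qquad e\coloneqq W^{\theta-\delta-1/4}-W^{3\pi/2}
\]
belong to~$E$. The eight vortices involved have pairwise disjoint supports, with one exception: the vortex $V_p$ of $e$ lies in the core of the vortex $V_{c,1/10}$ of $a$, as $r+\rho<\frac1{20}$. By Lemma~\ref{L:vortex}, $B(a,a)=0$, and $z(t)\coloneqq e-V_p+V_{c+\rme^{\rmi t}(p-c)}$ solves $\dot z+\clB(a)z=0$ with $z(0)=e$. By Lemma~\ref{L:steady}, $z(t)-e\in E$. So all points of the circle $\p D(c,r)$ are equivalent.

Taking $c=-1$, every point of $D(-1,\frac1{25})$ is equivalent to a point $p'$ of the unit circle lying in the same disk. Taking for $c$ the midpoint of the short arc from $p'$ to $-1$, we get $p'\sim-1$. This proves~\eqref{Vdiff}.

\subsection{Stresses supported in a disk}
Let $\clD\coloneqq D(-1,\frac1{100})$. We show that
\begin{equation}\label{stress}
\clS\coloneqq\{\Pi\diver\Sigma\mid\Sigma\in\Cc(\clD)^{2\times2},\ \Sigma=\Sigma^\top\}\subset E.
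\end{equation}
Fix a unit vector $v$ and $0<\mu<\rho$. For $p\in\clD$, the fields $a_\pm\coloneqq V_{p\pm\mu v}-V_{-1\pm0.03}$ belong to $E$ by~\eqref{Vdiff}. The vortices $V_{p\pm\mu v}$ are supported in $D(-1,0.02)$; the other two are supported outside this disk and away from each other. Thus $B(a_+,a_+)=0$, and Lemma~\ref{L:steady} together with~\eqref{clB} gives
\[
\clB(a_+)a_-=\Pi\diver\Theta_\mu(\cdot-p)\in E,\qquad\Theta_\mu\coloneqq V_{\mu v}\otimes V_{-\mu v}+V_{-\mu v}\otimes V_{\mu v}.
\]
Integrating in $p$ against $\phi\in\Cc(\clD)$, we obtain $\Pi\diver(\phi*\Theta_\mu)\in E$. Now,
\[
\Theta_\mu(x)=m_\mu(x)\bigl((x-\mu v)^\perp\otimes(x+\mu v)^\perp+(x+\mu v)^\perp\otimes(x-\mu v)^\perp\bigr),
\]
where $m_\mu(x)\coloneqq\chi(|x-\mu v|/\rho)\chi(|x+\mu v|/\rho)$ is nonnegative, positive at the origin, and supported in $\{|x|^2\le\rho^2-\mu^2\}$. On this set the matrix in brackets tends uniformly to $-2\rho^2v^\perp\otimes v^\perp$ as $\mu\to\rho$. Hence
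\[
\bigl(\textstyle\int m_\mu\bigr)^{-1}\phi*\Theta_\mu\to-2\rho^2\phi\,v^\perp\otimes v^\perp\quad\text{in }\clC^\infty.
\]
The matrices $v^\perp\otimes v^\perp$ span the symmetric ones and $E$ is closed, so~\eqref{stress} follows.

\subsection{Forces supported in a disk}
The divergence of a stress has no net force and no net torque. To deal with these three quantities, let $\clR\coloneqq\{v+cx^\perp\mid v\in\R^2,\ c\in\R\}$ be the space of rigid fields. Let $\clK\subset\clR$ consist of the rigid fields tangent to $\p\Omega$ in the bounded case, and of the constant fields in the periodic case. Then $\clK\subset X$. As rigid fields have antisymmetric gradients, \eqref{clB} gives
\begin{equation}\label{killing}
(\Pi g,\xi)=(g,\xi)\quad\text{and}\quad(\clB(a)z,\xi)=0,\qquad\text{for }\xi\in\clK,\quad g\in L^2(\Omega)^2,\quad a,z\in X.
\end{equation}
For $a\in\clS$ we have $\curl a\in\Cc(\clD)$, and so
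\[
B(a,a)=\Pi g_a,\qquad g_a\coloneqq(\curl a)a^\perp\in\Cc(\clD)^2.
\]

\begin{lemma}\label{L:S}
The space $\clS$ has the following properties.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $g\in\Cc(\clD)^2$ is orthogonal to $\clR$, then $\Pi g\in\clS$.
\item For each $\xi\in\clR\setminus\clK$ there is $a\in\clS$ with $(g_a,\xi)<0$.
\item For each $x\in\Omega$ we have $\{a(x)\mid a\in\clS\}=\R^2$.
\end{enumerate}
\end{lemma}
The proof is in Appendix~\ref{Apx:S}. We deduce that
\begin{equation}\label{forces}
B(a,a)\in E\ \text{ for all }a\in\clS,\qquad\Pi g\in E\ \text{ for all }g\in\Cc(\clD)^2\text{ orthogonal to }\clK.
\end{equation}
For $g\in\Cc(\clD)^2$, let $m(g)$ be the functional $\xi\mapsto(g,\xi)$ on~$\clR$. The finite sums $\sum_im(g_{a_i})$, with $a_i\in\clS$, form a convex cone. By~\eqref{killing} this cone lies in the annihilator $\clK^\circ$ of $\clK$, and by Lemma~\ref{L:S}(ii) it lies in no closed half-space of~$\clK^\circ$. Since the dimension is finite, it equals~$\clK^\circ$.

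Given $a\in\clS$, we can thus find $a_i\in\clS$ with $m(g_a+\sum_ig_{a_i})=0$. By Lemma~\ref{L:S}(i) and~\eqref{stress}, $B(a,a)+\sum_iB(a_i,a_i)\in E$, and~\ref{S2} gives $B(a,a)\in E$. Given $g$ orthogonal to $\clK$, we can find $a_i\in\clS$ with $m(g-\sum_ig_{a_i})=0$. Then $\Pi g\in\sum_iB(a_i,a_i)+\clS\subset E$. This proves~\eqref{forces}.

\subsection{Propagation to the whole domain}
Let $(\xi_j)$ be a basis of $\clK$, possibly empty, and choose $\beta_j\in\Cc(\clD)^2$ with $(\beta_i,\xi_j)=\delta_{ij}$. Define
\[
Pg\coloneqq g-\textstyle\sum_j(g,\xi_j)\beta_j,\qquad\clG\coloneqq\{g\in\Cc(\Omega)^2\mid\Pi Pg\in E\}.
\]
The field $Pg$ is orthogonal to $\clK$, so $\Cc(\clD)^2\subset\clG$ by~\eqref{forces}.

Let $a\in\clS$, with flow $\varphi_t$, and let $g_0\in\clG$. We transport $g_0$ as a one-form, $g(t)\coloneqq(\mathrm D\varphi_{-t})^\top g_0\circ\varphi_{-t}$. By Cartan's formula,
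\[
\dot g+\nabla(a\cdot g)+(\curl g)a^\perp=0.
\]
Put $z\coloneqq\Pi Pg$ and $c_j\coloneqq(g,\xi_j)$. By~\eqref{clB},
\[
\dot z+\clB(a)z=\Pi h,\qquad h\coloneqq(\curl a)z^\perp-\textstyle\sum_j\bigl(\dot c_j\beta_j+c_j(\curl\beta_j)a^\perp\bigr)\in\Cc(\clD)^2.
\]
By~\eqref{killing}, both $z$ and $\clB(a)z$ are orthogonal to $\clK$ at all times, hence so is~$h$. Thus $\Pi h\in E$ and $B(a,a)\in E$, by~\eqref{forces}, and Lemma~\ref{L:steady} gives $g(t)\in\clG$ for $t\ge0$.

It follows that $\Cc(\varphi(\clD))^2\subset\clG$ for every $\varphi$ in the group generated by the flows of the fields in~$\clS$. By Lemma~\ref{L:S}(iii) and the inverse function theorem, the orbits of this group in $\Omega$ are open. As $\Omega$ is connected there is only one orbit, so the sets $\varphi(\clD)$ cover~$\Omega$. A partition of unity gives
\begin{equation}\label{allG}
\clG=\Cc(\Omega)^2.
\end{equation}

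\subsection{Conclusion}
In the periodic case, a field $g\in X$ with zero mean satisfies $g=\Pi Pg$, and so $g\in E$ by~\eqref{allG}.

In the bounded case, no nonzero constant field is tangent to~$\p\Omega$. Hence either $\clK=\{0\}$, or $\clK$ is spanned by a single field $\xi_1=v+x^\perp$. In the latter case $(V_{p,r},\xi_1)=\int\chi(|x-p|/r)|x-p|^2\,\rmd x>0$ for each vortex, so $(\Phi,\xi_1)>0$. Since $(\Phi,\xi_1)\Pi\beta_1=\Phi-\Pi P\Phi\in E$, we get $\Pi\beta_1\in E$. In both cases, \eqref{allG} gives $\Pi\,\Cc(\Omega)^2\subset E$.

The projection $\Pi$ changes neither the vorticity nor the circulations. By~\ref{F1} and~\ref{F2}, the space $E$ therefore contains every $y\in X_0$ with $\curl y\in\Cc(\Omega)$. These fields are dense in $Z$, by~\ref{F2} and~\ref{F3}.\qed

\section{Proof of Theorem~\ref{T:bdry}}\label{S:bdry}
It remains to generate the circulations and the Taylor expansion of the vorticity at the boundary.

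\subsection{The additional actuators}
Fix a component $\Gamma=\Gamma_k$. Let $d$ be a positive multiple of the (positive) Dirichlet Green function of $\Omega$ with a fixed pole, normalized by $\int_\Gamma|\nabla d|=2\pi$. By Hopf's lemma, $J\coloneqq|\nabla d|^2>0$ near~$\Gamma$. With $\nabla s=-\nabla^\perp d$, we obtain conformal coordinates $(s,d)\in(\R/2\pi\Z)\times[0,\delta)$ on a collar of $\Gamma$, in which
\[
\Delta=J(\p_s^2+\p_d^2),\qquad\{\psi,w\}\coloneqq\nabla^\perp\psi\cdot\nabla w=J(\p_s\psi\,\p_dw-\p_d\psi\,\p_sw).
\]
Let $\zeta=\zeta(d)$ be a smooth cutoff, supported in the collar and equal to $1$ near $d=0$. Let $\alpha_1,\alpha_2,\alpha_3$ be nonzero, nonnegative smooth functions on $\Gamma$ with disjoint supports, such that $6J\alpha_3=1$ on some open arc $I'\subset\Gamma$. We set
\[
\Psi_k\coloneqq\nabla^\perp\bigl(\zeta(d)(\alpha_1(s)d+\alpha_2(s)d^2+\alpha_3(s)d^3)\bigr)\in X,
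\]
choosing the supports of $\zeta$ and of the $\alpha_i$ so that $\Psi_k$ is supported in~$\omega_k$. The circulation of $\Psi_k$ is nonzero on $\Gamma_k$ and zero on the other components. The vorticity $w_*\coloneqq\curl\Psi_k$ equals $2J\alpha_2$ on $\Gamma$, which is not constant. Hence
\begin{equation}\label{wstar}
\p_sw_*\ne0\ \text{ on some open arc }I\subset\Gamma,\qquad w_*=d+O(d^2)\ \text{ for }s\in I'.
\end{equation}

Let $E\coloneqq\clE(\{\Phi,\Psi_1,\dots,\Psi_\varkappa\})$, which contains $Z$ by Theorem~\ref{T:sat}. The vectors $\gamma(\Psi_k)$ span~$\R^\varkappa$. So, by~\ref{F2}, it suffices to prove that the closed space $\clW\coloneqq\curl(E\cap X_0)$ contains all smooth functions with zero mean.

\subsection{A Lie algebra of stream functions}
For $a,z\in X$, put $\clT_az\coloneqq\Pi((\curl z)a^\perp)$. Then
\[
\clT_az\in X_0,\qquad\curl\clT_az=a\cdot\nabla\curl z,\qquad\clB(a)z=\clT_az+\clT_za.
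\]
Let $a\in Z$. Then $\clT_za\in Z$ for all $z\in X$; in particular $B(a,a)=\clT_aa\in Z$. By Lemma~\ref{L:steady}, $\clT_aE\subseteq E$. Further, let $\varphi_t$ be the flow of $a$, let $w\in\clW$, and let $z(t)\in X_0$ have vorticity $w\circ\varphi_{-t}$. Then $\dot z+\clB(a)z=\clT_za\in E$, and the same lemma shows that
\begin{equation}\label{Wflow}
\clW\text{ is invariant under the flows of the fields in }Z.
\end{equation}

Let $\mathfrak g$ be the space of $\psi\in\clC^\infty(\overline\Omega)$, vanishing on $\p\Omega$, such that $\clT_{\nabla^\perp\psi}E\subseteq E$. It is closed and it contains $\Cc(\Omega)$. By the Jacobi identity and~\ref{F2}, it is a Lie algebra for $\{\cdot,\cdot\}$. Note that
\begin{equation}\label{gW}
\{\psi,\curl z\}\in\clW\quad\text{for all }\psi\in\mathfrak g,\ z\in E.
\end{equation}
For integers $m\ne0$, let $\psi_m\coloneqq\zeta(d)\rme^{\rmi ms}\sinh(md)$. This function is harmonic near $\p\Omega$, and $\nabla^\perp\psi_m$ has zero circulations. So the real and imaginary parts of $\nabla^\perp\psi_m$ are in $Z$, and $\psi_m$ belongs to the complexification $\mathfrak g_{\mathbb C}$. Near $\Gamma$,
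\[
\{\psi_m,\psi_{m'}\}=\rmi mm'J\rme^{\rmi(m+m')s}\sinh((m-m')d).
\]
Thus, for each $l\in\Z$, we have $\zeta J\rme^{\rmi ls}\sinh(\mu d)\in\mathfrak g_{\mathbb C}$ for infinitely many $\mu>0$. Let $n\ge1$ be odd and $N\ge n$. Solving a Vandermonde system in the numbers $\mu^2$, we find a linear combination of these functions $\sinh(\mu d)$ which equals $d^n+O(d^{N+1})$. By~\ref{F3}, the function $\zeta J\rme^{\rmi ls}d^n$ is in the $\clC^N$-closure of $\mathfrak g_{\mathbb C}$ for every $N$, hence in~$\mathfrak g_{\mathbb C}$. Write $J_0\coloneqq J|_\Gamma$. Expanding $h/J_0$ in Fourier series, we arrive at
\[
\psi^n_h\coloneqq\zeta\tfrac J{J_0}h(s)d^n=h(s)d^n+O(d^{n+1})\in\mathfrak g,\qquad\text{for all odd }n\text{ and all }h\in\clC^\infty(\Gamma).
\]

\subsection{Taylor coefficients of the vorticity}
For $n\ge0$, let $\clW_n$ be the space of $v\in\clC^\infty(\Gamma)$ for which some $w\in\clW$ equals $v(s)d^n+O(d^{n+1})$ near $\Gamma$ and vanishes near $\p\Omega\setminus\Gamma$. We claim that $\clW_n=\clC^\infty(\Gamma)$ for all~$n$.

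Let $n$ be odd. By~\eqref{gW}, $\{\psi^n_h,w_*\}\in\clW$. Its leading term gives $-nJ_0h\,\p_sw_*\in\clW_{n-1}$, and by~\eqref{wstar} we get $\Cc(I)\subset\clW_{n-1}$.

If $h\in\Cc(I')$, the same bracket equals $J_0h'd^n+O(d^{n+1})$, so $J_0h'\in\clW_n$. Given an open arc $I''$ with closure in $I'$, we can therefore find $v_0,v_1\in\clW_n$ with $v_0=1$ and $v_1=s$ on~$I''$. Brackets with $\psi^1_h$ show that
\[
J_0(nh'v-hv')\in\clW_n\quad\text{for all }v\in\clW_n,\ h\in\clC^\infty(\Gamma).
\]
For $h\in\Cc(I'')$, we apply this to the pairs $(sh,v_0)$ and $(h,v_1)$ and subtract. The result is $(n+1)J_0h\in\clW_n$, and so $\Cc(I'')\subset\clW_n$.

Thus each $\clW_n$, $n\ge0$, contains all smooth functions supported in some arc. The real and imaginary parts of $\nabla^\perp\psi_1$ restrict to the fields $-J_0\cos(s)\p_s$ and $-J_0\sin(s)\p_s$ on~$\Gamma$. These have no common zero, so the group generated by the two flows is transitive on~$\Gamma$. Each $\varphi$ in this group is the identity outside the collar. By~\eqref{Wflow}, if $v\in\clW_n$ then $\lambda^n\,v\circ\varphi\in\clW_n$, where $\lambda\coloneqq\p_d(d\circ\varphi)|_\Gamma>0$. A partition of unity proves the claim.

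Finally, let $w$ be smooth with zero mean, and let $N\ge0$. Using the claim for $n=0,\dots,N$ in turn, on each boundary component, we find $w_N\in\clW$ such that all derivatives of $w-w_N$ of order at most $N$ vanish on~$\p\Omega$. By~\ref{F3} and $Z\subset E$, the function $w$ is in the $\clC^N$-closure of~$\clW$. As $N$ is arbitrary and $\clW$ is closed, $w\in\clW$.\qed

\section{Proof of Theorems~\ref{T:one}--\ref{T:torus}}\label{S:concl}
In the bounded case $\gamma(B(y,y))=0$, by~\eqref{clB}. Hence smooth solutions obey Kelvin's law
\begin{equation}\label{kelvin}
\gamma(y(T))=\gamma(y_0)+\textstyle\int_0^T\gamma(f)\,\rmd t+\sum_{k=1}^M\gamma(\Phi_k)\int_0^Tu_k\,\rmd t.
\end{equation}

\subsection{Proof of Theorem~\ref{T:one}}
(i) The space $Z$ contains the compactly supported fields in $X$, which are dense in $H$~\cite[Ch.~I, Thm.~1.4]{Tem01}. Hence $P_FZ=F$, and there is $\ya'\in Z$ with $|\ya'-\ya|_0<\varepsilon/2$ and $P_F\ya'=P_F\ya$. By Theorem~\ref{T:sat}, we can apply Theorem~\ref{T:crit} in case~\ref{Yb}, with the target $\ya'$ and $L=P_F$.

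(ii) The condition is necessary by~\eqref{kelvin}, since $\gamma(\Phi)=0$ and $\gamma$ is continuous on~$W^{1,p}$. If it holds, then $\ya-y^0(T)\in X_0$. By~\ref{F2}, $Z$ is dense in $X_0$ for the $W^{1,p}$ norm. By Theorems~\ref{T:crit} and~\ref{T:sat}, each point of $y^0(T)+Z$ is a limit in $X$ of reachable states.

(iii) Here $y^0=0$, so the closure contains~$Z$. Conversely, the vorticity of a solution starts from zero, is transported by a flow of diffeomorphisms of $\overline\Omega$, and has a source with compact support in~$\Omega$. So $\curl y(T)\in\Cc(\Omega)$, and $y(T)\in Z$ by~\eqref{kelvin}.\qed

\subsection{Proof of Theorem~\ref{T:smooth}}
Density follows from Theorems~\ref{T:crit} and~\ref{T:bdry}. If $M<\varkappa$, then~\eqref{kelvin} confines $\gamma(y(T))$ to a proper affine subspace of $\R^\varkappa$, whereas $\gamma\colon X\to\R^\varkappa$ is onto and continuous for the $\clC^0$ norm.\qed

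\subsection{Proof of Theorem~\ref{T:torus}}
The field $\ya-y^0(T)$ has zero mean, so Theorems~\ref{T:crit} and~\ref{T:sat} apply with $L=P_F$. If $\nu>0$ and $y_0\in H$, then $y^0(T/2)\in X$ by parabolic smoothing, and we start controlling at time~$T/2$.\qed

\section{Final remarks}\label{S:final}
\subsection{On saturating sets}
Let $G_0\subset X$ be saturating in the sense of~\cite[Def.~2.2]{Rod24}, and let $U=G_0\cup\{B(h,h)\mid h\in G_0\}$. By Lemma~\ref{L:steady}, $\clE(U)$ is invariant under $\clB(h)$ for all $h\in G_0$, and is therefore dense in~$H$. So Theorem~\ref{T:crit} contains~\cite[Thm.~2.4]{Rod24} for smooth actuators. Actuators of finite regularity, which are allowed there, are not considered here.

\subsection{On the norms and the number of actuators}
Theorem~\ref{T:one}(ii) fails for $p=\infty$, for any actuators with compact support in~$\Omega$: if $y_0=0$ and $f=0$, the vorticity remains zero on~$\p\Omega$. We do not know whether $\varkappa$ actuators suffice in Theorem~\ref{T:smooth}. The proofs give no bound on the size of the inputs.

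\subsection{On Navier--Stokes equations}
If forces which are not divergence-free are admitted, the condition on the means in Theorem~\ref{T:torus} can be removed. Indeed, for $g_1,g_2\in\Cc(\omega)^2$ with linearly independent means we have $\clE(\{\Phi,\Pi g_1,\Pi g_2\})=X$. In a bounded domain with $\nu>0$, the fast flows of Section~\ref{S:crit} would create boundary layers, which Lemma~\ref{L:est} does not cover. Our construction uses planar vortices and does not address the three-dimensional case of Agrachev's problem.

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{subsection}{0}

\subsection{Proof of Lemma~\ref{L:est}}\label{Apx:est}
For $k=0$, we test~\eqref{pert} with $r$ and use $(B(v,r),r)=0$. This gives $\frac{\rmd}{\rmd t}|r|_0\le C_1R|r|_0+|h|_0$, and Gronwall's inequality applies.

For $k\ge3$ we follow~\cite{Tem75}. For $v,r\in X$ we have $B(v,r)=(v\cdot\nabla)r-\nabla p$, where
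\[
\Delta p=\textstyle\sum_{i,j}\p_iv_j\,\p_jr_i,\qquad\p_\bfn p=-r\cdot(v\cdot\nabla)\bfn\quad\text{on }\p\Omega.
\]
Since $W^{k-1,2}$ is an algebra, elliptic regularity gives $|\nabla p|_k\le C|v|_k|r|_k$. For derivatives $\p^\beta$ of order at most $k$, we have $((v\cdot\nabla)\p^\beta r,\p^\beta r)=0$ and $|[\p^\beta,v\cdot\nabla]r|_0\le C|v|_k|r|_k$. Hence
\[
|(B(v,r),r)_{W^{k,2}}|\le C|v|_k|r|_k^2.
\]
Moreover $|B(r,a)|_k\le C|a|_{\clC^{k+1}}|r|_k$, and the viscous term, present only on the torus, is dissipative in~$W^{k,2}$. Therefore
\[
\tfrac{\rmd}{\rmd t}|r|_k\le C_1(R+\epsilon|r|_k)|r|_k+|h|_k.
\]
As long as $\epsilon|r|_k\le1$, we get $|r|_k\le C\mu$ with $C\coloneqq\rme^{C_1(R+1)\tau}$. With $\delta\coloneqq1/(2C)$, a continuity argument shows that this holds on all of $[0,\tau]$.\qed

\subsection{Proof of Lemma~\ref{L:limit}}\label{Apx:limit}
Given $\widetilde z_0\in X$, let $y_\epsilon$ solve the Euler equations with force $\dot a+B(a,a)+\epsilon h$ and initial state $a(0)+\epsilon\widetilde z_0$. Then $(y_\epsilon-a)/\epsilon$ solves~\eqref{pert} with $\nu=0$. By Lemma~\ref{L:est} and the equation, this function and its time derivative stay bounded in each $W^{k,2}$ as $\epsilon\to0$. By the Arzel\`a--Ascoli theorem, a subsequence converges to a solution $\widetilde z\in\clC^1([0,\tau],X)$ of the linear equation, with $\widetilde z(0)=\widetilde z_0$. Uniqueness and the bounds on $S_a$ follow from Lemma~\ref{L:est} with $\epsilon=0$. To solve backwards, replace $a(t)$ by $-a(\tau-t)$.

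The difference $r\coloneqq z_n-\widetilde z$ solves
\[
\dot r+\clB(a_n+\epsilon_n\widetilde z)r+\epsilon_n\bigl(B(r,r)-\nu\Delta r\bigr)=h_n-h-\clB(a_n-a)\widetilde z-\epsilon_n\bigl(B(\widetilde z,\widetilde z)-\nu\Delta\widetilde z\bigr),
\]
and the right-hand side tends to zero in $\clC([0,\tau],\widehat\clY)$. In case~\ref{Ya}, take $\widetilde z_0=z_0$ and apply Lemma~\ref{L:est} for each $k\ge3$. In case~\ref{Yb}, that lemma gives $\limsup_n\sup_t|r|_0\le C|z_0-\widetilde z_0|_0$, with $C$ depending only on $a$ and~$\tau$. We conclude by letting $\widetilde z_0\to z_0$ in~$H$.\qed

\subsection{Proof of Lemma~\ref{L:S}}\label{Apx:S}
Each $a\in\clS$ has the form $a=\diver\Sigma-\nabla p$, where $\Delta p=\diver\diver\Sigma$ and, in the bounded case, $\p_\bfn p=0$.

\smallskip\noindent
\emph{Item (i).} By~\ref{F1}, $g_i=\sum_j\p_jG_{ij}$ with $G_{ij}\in\Cc(\clD)$. The condition $(g,x^\perp)=0$ says that $G_{12}-G_{21}$ has zero mean, so it equals $\diver v$ for some $v\in\Cc(\clD)^2$. Then $\Sigma_{ij}\coloneqq G_{ij}-(\nabla^\perp v_i)_j$ is symmetric and $\diver\Sigma=g$.

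\smallskip\noindent
\emph{Item (ii), bounded case.} We have $g_a=\diver(a\otimes a-\frac12|a|^2\mathbf 1)$, the gradient of $\xi$ is antisymmetric, and $a\cdot\bfn=0$. Hence
\[
(g_a,\xi)=-\tfrac12\textstyle\int_{\p\Omega}(a\cdot\bft)^2\,\xi\cdot\bfn.
\]
The function $\xi\cdot\bfn$ has zero integral and is not identically zero, so it is positive on some arc. It is enough to prove that the closure of $\{a\cdot\bft\mid a\in\clS\}$ in $L^2(\p\Omega)$ has finite codimension, for then this closure contains a nonzero function supported in that arc.

Let $h\in L^2(\p\Omega)$ be orthogonal to all the traces $a\cdot\bft=-\p_\bft p$. By the $W^{2,2}$ estimate for the Neumann problem and the Riesz theorem, there is $\phi\in L^2(\Omega)$ such that
\[
(\phi,\Delta p)=\textstyle\int_{\p\Omega}h\,\p_\bft p\quad\text{for all }p\in\clC^\infty(\overline\Omega)\text{ with }\p_\bfn p=0.
\]
Taking $p\in\Cc(\Omega)$, we see that $\phi$ is harmonic. By the choice of $h$, $(\phi,\diver\diver\Sigma)=0$ for all symmetric $\Sigma$ supported in $\clD$, so $\nabla^2\phi=0$ in~$\clD$. By analyticity, $\phi$ is affine in~$\Omega$. Green's formula now gives $\int_{\p\Omega}h\,\p_\bft p=-\int_{\p\Omega}p\,\bfn\cdot\nabla\phi$, where $p|_{\p\Omega}$ is an arbitrary smooth function. Thus $\p_\bft h=\bfn\cdot\nabla\phi$, and $h$ lies in a space of dimension at most $\varkappa+2$.

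\smallskip\noindent
\emph{Item (ii), periodic case.} Move the origin to the center of $\clD$, and let $\Omega_\ell\coloneqq(-\ell,\ell)^2$. By~\eqref{killing}, it suffices to show that
\[
\mathfrak q(a)\coloneqq(g_a,x^\perp)=\textstyle\int_{\p\Omega_\ell}\bigl((a\cdot\bfn)a-\frac12|a|^2\bfn\bigr)\cdot x^\perp
\]
takes both signs on~$\clS$. Let $\phi\in\Cc(\clD)$ be radial with $\int\phi\ne0$, and put $g\coloneqq(\p_1\phi,-\p_2\phi)$. Both $g$ and $g^\perp=(\p_2\phi,\p_1\phi)$ are divergences of symmetric matrices supported in $\clD$, so $a\coloneqq\Pi g$ and $b\coloneqq\Pi g^\perp$ belong to~$\clS$. Write $g=\nabla^\perp\psi+\nabla p$ with $\psi$ and $p$ periodic. Then $a=\nabla^\perp\psi$ and $b=\nabla^\perp p$, so $b=-a^\perp$ outside~$\clD$.

By symmetry, $a_i$ is odd in $x_i$. Being periodic, it vanishes for $x_i=\pm\ell$. So on $\p\Omega_\ell$ we have $a=\sigma\bft$ and $b=\sigma\bfn$ for a scalar function~$\sigma$. Since $\bft\cdot x^\perp=\ell$ there,
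\[
\mathfrak q(a\pm b)=\pm\ell\textstyle\int_{\p\Omega_\ell}\sigma^2.
\]
Suppose that $\sigma$ vanishes identically. Then $\nabla p=-a=0$ on $\p\Omega_\ell$, so $p$ is constant there. The field $\eta\coloneqq(x_1,-x_2)$ is a divergence-free gradient, hence it is orthogonal on $\Omega_\ell$ to both $a$ and~$\nabla p$. This contradicts $(g,\eta)=-2\int\phi\ne0$.

\smallskip\noindent
\emph{Item (iii).} Suppose that $v\ne0$ and $v\cdot a(x)=0$ for all $a\in\clS$. Let $\phi$ solve $\Delta\phi=\diver(v\delta_x)$, with $\p_\bfn\phi=0$ in the bounded case. It is harmonic in $\Omega\setminus\{x\}$, and near $x$ it differs from $\frac{v\cdot(\cdot-x)}{2\pi|\cdot-x|^2}$ by a smooth function. For symmetric $\Sigma$ supported in $\clD\setminus\{x\}$,
\[
0=v\cdot a(x)=-v\cdot\nabla p(x)=\textstyle\int_\Omega\phi\,\Delta p=\int_\Omega\nabla^2\phi:\Sigma.
\]
So $\nabla^2\phi$ vanishes in $\clD\setminus\{x\}$ and, by analyticity, in the connected set $\Omega\setminus\{x\}$. This contradicts the singularity at~$x$.\qed

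\end{document}
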